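\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\la}{\lambda}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
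\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}

\title[Betti numbers of spaces of representations]{On the Betti numbers of spaces of surface group representations in groups of real rank one and of restricted type $A_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the equivariant Betti numbers of the space of representations of a closed surface group in every connected simple linear Lie group of real rank one, and in $\SL(3,\R)$, $\SL(3,\C)$, $\SL(3,\HH)$ and $E_{6(-26)}$. All components are treated, whether singular or not. We prove that Hitchin's Morse decomposition stays perfect on the singular stack of semistable Higgs bundles for these groups. Its critical sets parametrize holomorphic chains with a structure group, and we compute their cohomology by wall-crossing. The answer is written out for $\SO_0(n,1)$ and for $\SL(3,\R)$.
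\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a closed Riemann surface $X$ with genus $g\ge2$ and fundamental group $\pi$. For a connected semisimple Lie group $G$, write $\Hom_c(\pi,G)$ for the space of representations of topological type $c\in\pi_1(G)$. We are concerned with the series
$$
P^G_c(t)=\sum_k t^k\dim H^k_G\bigl(\Hom_c(\pi,G),\Q\bigr),
$$
where $G$ acts by conjugation. For compact $G$ it was found by Atiyah and Bott \cite{AB}. For non-compact $G$, Hitchin \cite{H1,H2} introduced a Morse function on the corresponding moduli space of Higgs bundles. It is perfect when that space is smooth, and its critical points are holomorphic chains. \'Alvarez-C\'onsul, Garc\'{\i}a-Prada and Schmitt \cite{AGS} proposed to compute the Betti numbers of the critical sets by varying the stability parameter of the chains. They singled out the isometry groups of complex hyperbolic spaces as a first goal.

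For $\GL(n,\C)$ in coprime degree this programme was carried out in \cite{GHS,GH}, and closed formulae were then obtained by Schiffmann \cite{Sch} and Mellit \cite{Me}. The smooth components for $\mathrm U(2,1)$ were treated by Gothen \cite{Go}. For many real groups, however, singularities cannot be avoided by a choice of topological type. Both components for $\SO_0(n,1)$, $n\ge4$, are singular, and so are the two components for $\SL(3,\R)$ other than Hitchin's. The singular cases computed so far are, to our knowledge, those of $\SL(2,\C)$ \cite{DWWW,DWW} and $\SU(2,1)$ \cite{WW}, together with their reductive and adjoint variants. They rest on a detailed analysis of the Yang--Mills--Higgs functional, whose index jumps along its critical sets.

In this paper we determine $P^G_c(t)$, for all $g$ and $c$, whenever $G$ is linear and locally isomorphic to one of
\begin{equation}\label{eq:list}
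\begin{gathered}
\SO_0(n,1),\quad \SU(n,1),\quad \Sp(n,1),\quad F_{4(-20)},\\
\SL(3,\R),\quad \SL(3,\C),\quad \SL(3,\HH),\quad E_{6(-26)}.
\end{gathered}
\end{equation}
These are the isometry groups of all the hyperbolic spaces and the collineation groups of the four projective planes. We show that, in spite of the singularities, there is an exact Morse formula
$$
P^G_c(t)=\sum_{(\la,d)}t^{2\ind(\la,d)}P(\cC_{\la,d}),
$$
in which the $\cC_{\la,d}$ are smooth stacks of chains and the indices are given by Riemann--Roch (Theorem \ref{thm:perfect}). We then give a recursion, involving only $g$ and the roots and weights of $G$, for every term on the right (Theorem \ref{thm:main}). For $\SO_0(n,1)$ the outcome is an explicit finite sum, valid for all $n\ge3$ (Theorem \ref{thm:so}). For $\SL(3,\R)$ we also treat the ordinary cohomology of the character variety (Theorem \ref{thm:sl3}). In genus two, for instance, its component with $w_2\ne0$ has Poincar\'e polynomial $1+2t^2+8t^3+18t^4+t^6$.

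The reason for perfection is that the Lie algebras of the groups \eqref{eq:list} do not contain two commuting copies of $\mathfrak{sl}(2,\R)$. We deduce from this that the obstruction space at a critical point has weight one for the scaling action. The equations of the stack then impose nothing on the downward directions. By Braden's theorem \cite{Br}, these are the only directions that contribute to cohomology. Sufficient conditions for perfection on singular varieties go back to Carrell and Goresky \cite{CG}, and a sign condition on the weights of obstructions is used by Halpern-Leistner \cite{HL} for derived categories.

Our computation of the critical sets follows the plan of \cite{AGS,GHS,GH}, adapted to an arbitrary structure group: we cross walls until the parameter is large. The last chamber is governed by the Jacobson--Morozov regular gradings of \cite{BCGT}. We count its points with Tamagawa measures, in the manner of Harder and Narasimhan \cite{HN}. The method does not solve the problem for groups outside \eqref{eq:list}; see \S\ref{sub:end}.

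\section{Definitions and basic facts}

Throughout, $G$ is the identity component of a real form of a connected complex semisimple group $G_\C$. Cohomology has rational coefficients, and $\omega$ is the canonical bundle of $X$.

\subsection{Higgs bundles}
Let $K_0\subset G$ be a maximal compact subgroup, $K\subset G_\C$ its complexification, and $\fg=\fk\oplus\fp$ the complexified Cartan decomposition. Choose a maximal torus $T\subset K$ and positive roots. The Killing form of $\fg$ is an inner product on $\ft=X_*(T)\otimes\Q$. The letter $\alpha$ runs over roots of $K$, and $\chi$ over weights of $\fp$, counted with multiplicity. For $\sigma\in\ft$, subscripts such as $\fg_{\sigma\ge k}$ denote sums of eigenspaces, and $P_\sigma\subset K$ is the parabolic subgroup with Lie algebra $\fk_{\sigma\ge0}$.

Let $L\supset T$ be a Levi subgroup of $K$ and $E$ an $L$-bundle of degree $d\in\pi_1(L)$. Its \emph{slope} $\mu(d)\in\ft$ is the vector, central in $L$, on which each character of $L$ takes the degree of the associated line bundle. If $\sigma$ is central in $L$, then
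\begin{equation}\label{eq:slope}
(\sigma,\mu(d))=\sum_k k\deg E(\fg_{\sigma=k}).
\end{equation}
The slope of a parabolic reduction is the slope of its Levi bundle.

A \emph{$G$-Higgs bundle} is a $K$-bundle $E$ with a section $\phi$ of $E(\fp)\otimes\omega$. It is \emph{semistable} if the Higgs vector bundle $(E(\fg),\operatorname{ad}\phi)$ is. Let $R$ be the moduli scheme of semistable $G$-Higgs bundles of type $c$ with a frame at a base point, and put $\cM_c=[R/K]$.

The scheme $R$ is a union of components of the fixed locus of an involution on Simpson's framed moduli scheme for $G_\C$ \cite[\S9]{Si}. By Luna's finiteness theorem \cite{Lu}, it has a good quotient $p\colon R\to M$ which is finite over Simpson's moduli space. Thus $M$ is quasi-projective, with a linearized action of $\C^*$ which scales $\phi$. Since the Hitchin map is proper, every point of $M$ has a limit as $s\in\C^*$ tends to $0$, and $M^{\C^*}$ is projective.

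The following comparison is proved for particular groups in \cite{DWW,WW}.

\begin{proposition}\label{prop:compare}
$H^*_G(\Hom_c(\pi,G))\cong H^*(\cM_c)$.
\end{proposition}

\begin{proof}
On both sides we may take $K_0$-equivariant cohomology. Let $\mathcal S$ be the space of framed solutions of Hitchin's equations. It maps $K_0$-equivariantly to $R$ and to $\Hom_c(\pi,G)$. By the non-abelian Hodge correspondence \cite{GGM}, these maps induce homeomorphisms $M\cong\mathcal S/K_0\cong\Hom_c(\pi,G)\git G$. Moreover, they send a solution to a point with closed orbit, and the stabilizer $\Gamma$ of the solution is a maximal compact subgroup of the stabilizer of that point.

Push forward the constant sheaves of the three Borel constructions to $M$. Locally over $M$, the spaces $R$ and $\Hom_c(\pi,G)$ retract onto their sets of minimal vectors, which meet each fibre in one $K_0$-orbit \cite{RS}. Hence all three direct images have stalk $H^*(B\Gamma)$, and the comparison maps are isomorphisms on stalks.
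\end{proof}

\subsection{Weights}
For a smooth equidimensional quotient stack $\cY$ of finite type we set
$$
P(\cY)=\sum_{k,w}(-1)^{k+w}\,t^w\dim\gr^W_wH^k(\cY).
$$
This is the Poincar\'e series if the cohomology is \emph{pure}, that is, if $H^k$ has weight $k$. The cohomology is pure if $\cY$ has a projective good moduli space, because the direct image of $\Q$ to that space is pure \cite{Ki}.

Poincar\'e duality and the additivity of compactly supported cohomology give
\begin{equation}\label{eq:add}
P(\cY)=\sum_i t^{2(\dim\cY-\dim\cY_i)}P(\cY_i)
\end{equation}
whenever the $\cY_i$ are smooth and $\bigsqcup\cY_i\to\cY$ is an equivalence on complex points. We call a smooth stack \emph{almost of finite type} if it has open quotient substacks of finite type whose complements have arbitrarily large codimension. The series $P$ extends to such stacks as a $t$-adic limit.

\subsection{Nilpotent elements}
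A \emph{normal triple} is an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $e,f\in\fp$ and $h\in\fk$. We allow the zero triple. Every nilpotent $e\in\fp$ belongs to a normal triple \cite{KR}.

\begin{definition}
The group $G$ is \emph{admissible} if it is simple and its restricted root system has type $A_1$, $BC_1$ or $A_2$.
\end{definition}

The admissible groups are those which are locally isomorphic to a group in \eqref{eq:list}.

\begin{lemma}\label{lem:commute}
Let $G$ be admissible. A nilpotent element of $\fp$ which commutes with a non-zero normal triple $(e,h,f)$ is zero.
\end{lemma}

\begin{proof}
The centralizer of the triple is reductive and stable under the Cartan involution. If the assertion fails, it contains a non-zero normal triple $(e',h',f')$. Then $x=e+f$ and $e'+f'$ are independent commuting semisimple elements of $\fp$. So the real rank exceeds one, and the type is $A_2$.

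The element $x$ is singular in a Cartan subspace, since it commutes with the nilpotent element $e'\in\fp$. It is sent to $-x$ by $\exp(i\pi h/2)\in K$, and hence by an element of the little Weyl group $S_3$. But a non-zero singular vector $(a,a,-2a)$ is not a permutation of its negative.
\end{proof}

Let $N$ be a line bundle and $y$ an everywhere nilpotent section of $E(\fp)\otimes N$. Choose a normal triple $(e,h,f)$ with $h\in\ft$ and with $e$ conjugate to the generic value of $y$. The stabilizer of $e$ lies in $P_h$. So $y$ defines a reduction of $E$ to $P_h$ on an open set, and this extends to $X$. We call it the \emph{Jacobson--Morozov reduction}. With respect to it, $y$ takes values in $\fp_{h\ge2}$, and any section commuting with $y$ takes values in $\fg_{h\ge0}$.

\begin{lemma}\label{lem:JM}
The slope $\mu$ of the Jacobson--Morozov reduction satisfies $(h,\mu)\ge-\frac12|h|^2\deg N$.
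\end{lemma}

\begin{proof}
For $k>0$, the map $(\operatorname{ad}y)^k\colon E(\fg_{h=-k})\to E(\fg_{h=k})\otimes N^k$ is generically bijective. The two graded pieces are dual to each other, so
$$
2\deg E(\fg_{h=k})\ge-k\dim\fg_{h=k}\deg N.
$$
Multiply by $k$, sum, and use \eqref{eq:slope}.
\end{proof}

\section{Chains with structure group and their deformations}

\subsection{Flats}
Consider in $\ft$ the affine hyperplanes $\alpha=0$ and $\chi=1$. A \emph{flat} is a non-empty intersection of some of them, $\ft$ itself included. To a flat $A$ we attach
\begin{itemize}
\item its direction $\vec A$ and the orthogonal projection $\pr_A\colon\ft\to\vec A$;
\item its point $\la_A$ nearest to the origin;
\item the Levi subgroup $K_A$ whose roots are those vanishing on $A$;
\item the sum $U_A\subset\fp$ of the weight spaces with $\chi\equiv1$ on $A$.
\end{itemize}
An \emph{$A$-chain} is a $K_A$-bundle $E$ with a section $\phi$ of $E(U_A)\otimes\omega$.

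For $\sigma\in\ft$, let $A[\sigma]$ be the smallest flat containing $A+\Q\sigma$. A \emph{$\sigma$-reduction} of an $A$-chain is a reduction of $E$ to $P_\sigma\cap K_A$ for which $\phi$ takes values in $(U_A)_{\sigma\ge0}$. Its \emph{graded chain} is a $B$-chain for $B=A[\sigma]$, of some degree $d'\in\pi_1(K_B)$ lying over $d=\deg E$. Note that $\pr_B\la_A=\la_A-\la_B$.

\subsection{Stability}
Let $(E,\phi)$ be an $A$-chain. The bundle $V=E(\fg)$ is graded by the eigenvalues $j$ of $\la_A$, and $\operatorname{ad}\phi$ maps $V_j$ to $V_{j+1}\otimes\omega$. For a rational number $\tau>-1$ and a graded subquotient $F$ of $V$, put
$$
\deg_\tau F=\sum_j(\deg F_j-\tau j\rk F_j).
$$
After twisting its terms by powers of $\omega$, the bundle $V$ becomes a direct sum of holomorphic chains in the sense of \cite{AGS}. The function $\deg_\tau$ corresponds to stability parameters with consecutive differences $2g-2+\tau$.

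Tensor products of semistable objects for $\deg_\tau$ are semistable. For polystable objects one takes the tensor product of the solutions of the vortex equations \cite{AG}, and the general case follows from the Jordan--H\"older filtration.

As in \cite[\S10]{AB}, the Harder--Narasimhan filtration of $V$, indexed by slopes, is therefore compatible with the bracket and the Killing form. By uniqueness it is also preserved by the Cartan involution and by the torus with cocharacter space $\vec A$. Hence it is induced by a $\sigma$-reduction, for a unique $\sigma$ which is dominant for $K_A$. We call this the \emph{canonical reduction}.

\begin{definition}
An $A$-chain is \emph{$\tau$-semistable} if its canonical vector $\sigma$ lies in $\vec A$. The stack of such chains of degree $d$ is $\cC_\tau(A,d)$.
\end{definition}

\begin{proposition}\label{prop:HN}
{\rm i)} An $A$-chain of degree $d$ is $\tau$-semistable if and only if every $\sigma$-reduction, of degree $d'$, satisfies
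\begin{equation}\label{eq:ss}
\bigl(\sigma,\ \mu(d')-\tau\la_A-\pr_A\mu(d)\bigr)\le0.
\end{equation}
Its canonical vector is then $\pr_A\mu(d)$.

{\rm ii)} A $\sigma$-reduction with $\sigma$ dominant is canonical if and only if its graded chain lies in $\cC_\tau(B,d')$, $B=A[\sigma]$, and
\begin{equation}\label{eq:can}
\sigma=\pr_B\mu(d')-\tau(\la_A-\la_B).
\end{equation}
\end{proposition}

\begin{proof}
i) Among all $\Q$-filtrations, the Harder--Narasimhan filtration is the unique maximum of $\sum_s(s\deg_\tau\gr_s-\frac12s^2\rk\gr_s)$. On a $\sigma$-reduction this function equals $(\sigma,\mu(d')-\tau\la_A)-\frac12|\sigma|^2$. On $\vec A$ it is maximal at $\pr_A\mu(d)$. Inequality \eqref{eq:ss} says that it does not increase from there in the direction of any reduction.

ii) A filtration is the Harder--Narasimhan filtration exactly when the split filtration of its graded object is. For a $B$-chain, the degrees $\deg_\tau$ formed with $\la_A$ and with $\la_B$ differ by $\tau$ times the weight of $\la_A-\la_B\in\vec B$. The two canonical vectors therefore differ by $\tau(\la_A-\la_B)$. Now apply i) to $B$.
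\end{proof}

If the chain is $\tau$-semistable, each isotypic summand of $V$ for $\vec A$ is semistable. Forget $\phi$ and consider the Harder--Narasimhan slopes of such a summand for $\deg_\tau$. Consecutive slopes differ by at most $2g-2+\tau$, since a larger gap would give a destabilizing invariant subbundle. So $\cC_\tau(A,d)$ is of finite type, and it is empty unless
\begin{equation}\label{eq:bound}
\bigl|\eta\bigl(\mu(d)-\tau\la_A-\pr_A\mu(d)\bigr)\bigr|\le(2g-2+\tau)\dim\fg
\end{equation}
for all weights $\eta$ of $\fg$.

There is an integer $D>0$, depending only on $G$, such that the order relations among $\tau$-slopes of subquotients of $V$ change only at points of $\frac1D\Z$. These points are the \emph{walls}. For a wall $\tau$ we write $\tau^\pm=\tau\pm\epsilon$, where $0<\epsilon<1/D$.

\subsection{Vanishing of obstructions}
The deformations of a $G$-Higgs bundle are governed by the complex
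$$
C^\bullet\colon E(\fk)\xrightarrow{\operatorname{ad}\phi}E(\fp)\otimes\omega .
$$
By Serre duality,
\begin{equation}\label{eq:H2}
\HH^2(C^\bullet)^*=\{\,y\in H^0(E(\fp))\mid[y,\phi]=0\,\}.
\end{equation}
The next result is the key to the paper.

\begin{proposition}\label{prop:key}
Let $G$ be admissible, and let $(E,\phi)$ be a semistable $G$-Higgs bundle with $\phi$ nilpotent. If \eqref{eq:H2} contains a non-zero nilpotent section $y$, then $E(\fg)$ is a semistable vector bundle.
\end{proposition}

\begin{proof}
Take the Jacobson--Morozov reduction of $y$ and put $F^k=E(\fg_{h\ge k})$. These subbundles are $\phi$-invariant, since $\phi$ commutes with $y$. Hence $\deg F^k\le0$. On the other hand, $\sum_k\deg F^k=(h,\mu)\ge0$ by \eqref{eq:slope} and Lemma \ref{lem:JM}. So every $F^k$ has degree zero, and the quotients $F^k/F^{k+1}$ are semistable Higgs bundles of degree zero.

Their Higgs fields are given by the component $\phi_0$ of $\phi$ in $\fp_{h=0}$, which is nilpotent because $\phi$ is. At a general point of $X$ it commutes with $h$ and $e$, and therefore with $f$. Lemma \ref{lem:commute} gives $\phi_0=0$. Thus $E(\fg)$ is an extension of semistable vector bundles of degree zero.
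\end{proof}

The deformation complex of an $A$-chain is the direct summand $C_A^\bullet\colon E(\fk_A)\to E(U_A)\otimes\omega$ of $C^\bullet$.

\begin{proposition}\label{prop:smooth}
In each of the following cases, $\HH^2(C_A^\bullet)$ vanishes on $\cC_\tau(A,d)$, so that this stack is smooth:

{\rm i)} $\tau>0$;

{\rm ii)} $\tau=0$, $G$ is admissible, $\pr_A\mu(d)=0$ and $\mu(d)\ne0$.
\end{proposition}

\begin{proof}
A non-zero element of the dual space is a section $y$ as in \eqref{eq:H2} whose weight is identically $-1$ on $A$. In case i), it generates a subchain of $\tau$-slope at least $\tau$ in the summand of $V$ on which $\vec A$ acts trivially. This is impossible, as that summand is semistable of slope zero.

In case ii), $V$ is semistable as a graded Higgs bundle. It is then semistable as a Higgs bundle, because its Harder--Narasimhan filtration is graded. The sections $\phi$ and $y$ are nilpotent, having non-zero weight. By Proposition \ref{prop:key}, $V$ is a semistable vector bundle. But it has a summand of positive degree, since $\mu(d)\ne0$.
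\end{proof}

We write $P_\tau(A,d)=P(\cC_\tau(A,d))$ when the stack is smooth. In case ii) this includes $\tau=0^\pm$, since $\cC_{0^\pm}$ is open in $\cC_0$. If $\la_A=0$, then $U_A=0$ and we get the stack of semistable $K_A$-bundles for every $\tau$.

\section{Perfection of the Morse decomposition}

\subsection{The strata}
For $\la\in\ft$, let $a_\la(s)=(\la(s)^{-1},s)$. This is a rational one-parameter subgroup of $K\times\C^*$; we tacitly pass to a multiple when we let it act on $R$.

Let $x\in R$, and let $M'$ be an invariant affine open subset of $M$ containing $\lim_{s\to0}s\cdot p(x)$. Functions of negative weight on $M'$ vanish at $p(x)$. So $x$ is an unstable point of the affine scheme $p^{-1}(M')$, for the action of $K\times\C^*$ linearized by a character of the second factor. By Kempf's theorem \cite{Ke}, there is a unique shortest dominant $\la$ such that some point of $Kx$ has a limit under $a_\la$. It does not depend on $M'$, and we call it the \emph{type} of $x$.

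Let $Z$ be a connected component of the set of points of type $\la$ which are fixed by $a_\la$. Let $Y$ be the set of points which flow to $Z$ under $a_\la$. The theory of Kempf and Hesselink, in the affine form of \cite[\S2]{Ho}, shows that $Z$ is open in the fixed locus of $a_\la$ and that
$$
S=KY\cong K\times_{P_{-\la}}Y
$$
is locally closed. The finitely many sets $S$ partition $R$.

Order them first by the weight of the ample line bundle of $M$ along $p(Z)$, as in the Bia{\l}ynicki-Birula decomposition of $M$, and then by $|\la|$. Then the union $R_{\le S}$ of $S$ and the preceding strata is open, and $S$ is closed in it. The points of type $0$ are those with $E(\fg)$ semistable. They form an open set, which we place first.

\begin{definition}
A \emph{critical datum} of type $c$ is a pair $(\la,d)$ of the following kind. The vector $\la\in\ft$ is dominant and equals $\la_A$, where $A$ is the smallest flat containing $\la$. The degree $d\in\pi_1(K_A)$ maps to $c$ and satisfies $\pr_A\mu(d)=0$. If $\la\ne0$, we also require $\mu(d)\ne0$. We put $\cC_{\la,d}=\cC_{0^-}(A,d)$ and
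\begin{equation}\label{eq:ind}
\ind(\la,d)=\sum_{\chi(\la)>1}\bigl(g-1+\chi(\mu(d))\bigr)+\sum_{\alpha(\la)>0}\bigl(g-1-\alpha(\mu(d))\bigr).
\end{equation}
\end{definition}

\begin{proposition}\label{prop:centres}
{\rm i)} The stacks $[Z/K_A]$ are the connected components of the stacks $\cC_{\la,d}$, for the critical data of type $c$.

{\rm ii)} They have projective good moduli spaces.
\end{proposition}

\begin{proof}
i) Let $A$ be the smallest flat containing $\la$. The fixed points of $a_\la$ are the framed $A$-chains which are semistable as Higgs bundles. These are the $0$-semistable ones with $\pr_A\mu(d)=0$. Such a point is fixed by $a_{\la'}$ for all $\la'\in A$, so it can have type $\la$ only if $\la=\la_A$.

By the Rees construction, limits in $R$ under one-parameter subgroups $\sigma$ of $K_A$ correspond to $\sigma$-reductions with $(\sigma,\mu(d'))=0$. If such a reduction has $(\sigma,\la)>0$, then $\la-\epsilon\sigma$ is a shorter vector which gives a limit. Conversely, suppose that the type is shorter than $\la$. By Kempf's theorem, an optimal $\la'$ can be chosen to commute with $\la$, and then $\sigma=\la-\la'$ gives such a reduction.

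Thus the point has type $\la$ if and only if $(\sigma,\mu(d'))=0$ implies $(\sigma,\la)\le0$. By \eqref{eq:ss}, this is $0^-$-semistability. Taking $\sigma=\la$ shows that $\mu(d)\ne0$ if $\la\ne0$.

ii) By \cite{Lu}, the quotient by $K_A$ of the fixed locus of $a_\la$ is finite over $M$. Its image lies in $M^{\C^*}$, so it is projective. By i), $Z$ is a component of the semistable locus for a character of $K_A$ proportional to $(\la,\cdot)$. Hence $Z\git K_A$ is projective too.
\end{proof}

\subsection{The Morse formula}

\begin{theorem}\label{thm:perfect}
Let $G$ be admissible. Then $H^*(\cM_c)$ is pure, the stratification of $R$ is equivariantly perfect, and
\begin{equation}\label{eq:morse}
P^G_c(t)=\sum_{(\la,d)}t^{2\ind(\la,d)}P(\cC_{\la,d}),
\end{equation}
the sum being over the critical data of type $c$. Each $\cC_{\la,d}$ is smooth with pure cohomology, and only finitely many are non-empty.
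\end{theorem}

\begin{proof}
The last sentence follows from Propositions \ref{prop:smooth} and \ref{prop:centres}. Fix a stratum $S$, with $Z$, $Y$ and $(\la,d)$ as above, and a point $z\in Z$. At $z$, the complex $C^\bullet$ is the direct sum of the complexes
$$
C^\bullet_j\colon E(\fk_{\la=j})\longrightarrow E(\fp_{\la=j+1})\otimes\omega ,
$$
and $a_\la$ acts on $C^\bullet_j$ with weight $-j$.

\emph{Step 1: $\HH^2(C^\bullet)$ has weight one.} If $\la=0$, this is clear. Otherwise $\mu(d)\ne0$, so $E(\fg)$ is unstable. For $j\ne-1$, an element of $\HH^2(C_j^\bullet)^*$ is a section $y$ of non-zero $\la$-weight, and hence nilpotent. It vanishes by Proposition \ref{prop:key}.

\emph{Step 2: the downward flow is an affine bundle.} Let $\rho^-\colon Y^-\to Z$ be the scheme of points which tend to $Z$ under $a_\la(s)$ as $s\to\infty$. Formally near $z$, the scheme $R$ is the zero locus of an $a_\la$-equivariant map $T_zR\to\HH^2(C^\bullet)$. By Step 1, this map vanishes on the subspace of weights $\le0$. So $Y^-$ is smooth along $Z$. Since it is contracted to $Z$, it is smooth everywhere and $\rho^-$ is an affine bundle.

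The rank $r$ of $\rho^-$ is the dimension of the negative part of $T_zR$. Put $l=\dim K/P_{-\la}=\dim\fk_{\la>0}$. The exact sequence
$$
0\to\HH^0(C^\bullet)\to\fk\to T_zR\to\HH^1(C^\bullet)\to0
$$
and Riemann--Roch give
$$
r-l=\sum_{j>0}\bigl(\dim\HH^1(C_j^\bullet)-\dim\HH^0(C_j^\bullet)\bigr)=\ind(\la,d).
$$

\emph{Step 3: cohomology with supports in $S$.} Write $i_S$ and $i_Y$ for the inclusions into $R$, and $\rho^+\colon Y\to Z$ for the limit map. Since $Y$ is a fibre of the equivariant fibration $S\to K/P_{-\la}$, we have $(i_S^!\Q)|_Y=i_Y^!\Q[2l](l)$. Hence
\begin{align*}
H^k_K(R_{\le S},R_{\le S}\setminus S)&=H^k_{P_{-\la}}\bigl(Y,(i_S^!\Q)|_Y\bigr)\\
&=H^{k+2l}_{K_A}\bigl(Z,\rho^+_*i_Y^!\Q\bigr)(l).
\end{align*}

Braden's theorem \cite{Br} states that $\rho^+_*i_Y^!\mathcal F\cong\rho^-_!(\mathcal F|_{Y^-})$ for every complex $\mathcal F$ which is equivariant under $a_\la$. It applies here because $R$ is covered by invariant affine open sets, which embed equivariantly in vector spaces. The isomorphism is built from adjunction maps, so it is $K_A$-equivariant and respects mixed Hodge structures.

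By Step 2, $\rho^-_!\Q=\Q[-2r](-r)$. With $i=\ind(\la,d)$, we conclude that
\begin{equation}\label{eq:thom}
H^k_K(R_{\le S},R_{\le S}\setminus S)\cong H^{k-2i}([Z/K_A])(-i).
\end{equation}

The right-hand side of \eqref{eq:thom} is pure of weight $k$. By induction over the strata, $H^*_K(R_{\le S})$ is pure, and all connecting homomorphisms vanish because they join groups of different weights. Together with Proposition \ref{prop:compare}, this gives \eqref{eq:morse}.
\end{proof}

\begin{corollary}
For admissible $G$, the restriction map from $H^*_G(\Hom(\pi,G))$ to $H^*_{K_0}(\Hom(\pi,K_0))$ is surjective.
\end{corollary}

\begin{proof}
It is the restriction to the open stratum $\la=0$.
\end{proof}

\section{Wall-crossing}

It remains to compute the series $P_{0^-}(A,d)$. For a $\sigma$-reduction of degree $d'$ we put
$$
m_A(\sigma,d')=\sum_{\chi(\sigma)<0}\bigl(g-1+\chi(\mu(d'))\bigr)+\sum_{\alpha(\sigma)<0}\bigl(g-1-\alpha(\mu(d'))\bigr),
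$$
where $\chi$ now runs over the weights of $U_A$ and $\alpha$ over the roots of $K_A$. This is minus the Euler characteristic of the part of $C_A^\bullet$ of negative $\sigma$-weight.

\subsection{Crossing one wall}

\begin{proposition}\label{prop:wall}
Let $\tau$ be a wall at which Proposition {\rm\ref{prop:smooth}} applies to $(A,d)$. For either sign,
\begin{equation}\label{eq:wall}
P_\tau(A,d)=\sum_{(B,d')}t^{2m_A(\sigma,d')}P_{\tau^\pm}(B,d'),\qquad\sigma=\pm(\la_B-\la_A).
\end{equation}
The sum is over the flats $B$ such that $\sigma$ is dominant for $K_A$ and $B=A[\sigma]$, and over the $d'\in\pi_1(K_B)$ above $d$ with
\begin{equation}\label{eq:onwall}
\pr_B\mu(d')=\pr_A\mu(d)+\tau(\la_A-\la_B).
\end{equation}
\end{proposition}

\begin{proof}
Take an $A$-chain of degree $d$ and its canonical reduction for $\tau\pm\epsilon$, with graded chain of type $(B,d')$. As $\epsilon\to0$ the reduction stays the same, and the vector \eqref{eq:can} tends to the canonical vector for $\tau$. Thus the chain is $\tau$-semistable if and only if \eqref{eq:onwall} holds. In that case its canonical vector for $\tau\pm\epsilon$ is $\pr_A\mu(d)+\epsilon\sigma$.

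Let $\cY_{B,d'}$ be the stack of $A$-chains with a $\sigma$-reduction whose graded chain lies in $\cC_{\tau^\pm}(B,d')$. By Proposition \ref{prop:HN}, these stacks partition the points of $\cC_\tau(A,d)$.

The graded chains themselves lie in $\cC_\tau(A,d)$, so $\HH^2(C_A^\bullet)$ vanishes on them in every $\sigma$-weight. Building a reduction one weight at a time, we see that $\cY_{B,d'}\to\cC_{\tau^\pm}(B,d')$ is a tower of torsors under the vector bundle stacks $[\HH^1/\HH^0]$ of the parts of positive weight. Hence $\cY_{B,d'}$ is smooth, has codimension $m_A(\sigma,d')$, and has the same cohomology as its base. Now apply \eqref{eq:add}.
\end{proof}

The sum is finite, by \eqref{eq:bound}. The term with $B=A$ is $P_{\tau^\pm}(A,d)$. If $\tau=0$, every $(B,d')$ in the sum again satisfies Proposition \ref{prop:smooth}, ii), because $\mu(d)$ is a projection of $\mu(d')$.

\subsection{Large parameters}
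We call a flat $A$ \emph{regular} if there is a normal triple $(e,2\la_A,f)$ with $e\in U_A$. Then $[\fk_A,e]=U_A$, so these elements $e$ form the open orbit of $K_A$ in $U_A$. For regular $A$, let $\cZ(A,d)$ be the stack of $A$-chains of degree $d$ for which $\phi$ lies generically in the open orbit. It is smooth, since the differential of $C^\bullet_A$ is generically surjective.

\begin{proposition}\label{prop:large}
{\rm i)} There is an explicit $\tau_0(A,d)$ such that $\cC_\tau(A,d)$ is independent of $\tau>\tau_0$. This stack is empty if $A$ is not regular, and is contained in $\cZ(A,d)$ otherwise. We denote its series by $P_\infty(A,d)$.

{\rm ii)} If $A$ is regular and $\cZ(A,d)$ is almost of finite type, then
\begin{equation}\label{eq:infty}
P(\cZ(A,d))=\sum_{(B,d')}t^{2m_A(\sigma,d')}P_\infty(B,d'),\qquad\sigma=\pr_B\mu(d').
\end{equation}
The sum is over the flats $B$ with $\la_B=\la_A$ and the $d'$ above $d$ for which $\sigma$ is dominant for $K_A$ and $B=A[\sigma]$. It converges $t$-adically.
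\end{proposition}

\begin{proof}
i) Let $(E,\phi)$ be $\tau$-semistable. Complete the generic value $e$ of $\phi$ to a normal triple with $h\in\fk_A$, and conjugate $h$ into $\ft$. The Jacobson--Morozov reduction of $\phi$ is then a $\sigma$-reduction for $\sigma=h/2-\la_A$.

For $z\in\ft$ we have $(z,h)=([z,e],f)$. So $h$ is orthogonal to every $z$ which commutes with $e$, in particular to $\sigma$ and to $\vec A$. It follows that
$$
\sigma\perp\vec A,\qquad(\sigma,\la_A)=-|\sigma|^2,\qquad|h|\le2|\la_A|.
$$
Now \eqref{eq:ss} and Lemma \ref{lem:JM} give
$$
\tau|\sigma|^2\le(\la_A,\mu(d))+(2g-2)|\la_A|^2 .
$$
There are finitely many possible $h$. This inequality therefore provides $\tau_0\ge0$ beyond which $\sigma=0$, that is, $h=2\la_A$.

Consider a non-empty stratum in \eqref{eq:wall} for $\tau>\tau_0$. Its graded chains are $\tau$-semistable $A$-chains, so $U_B$ contains an $e$ with $h=2\la_A$. Since $\vec B$ commutes with $e$, it is orthogonal to $\la_A$. Thus $\la_B=\la_A$, and hence $B=A$. So nothing changes at the wall.

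ii) For a chain in $\cZ(A,d)$, the generic fibre of $V$ is an $\mathfrak{sl}_2$-module with $e=\phi$ and $h=2\la_A$. Hence every graded invariant subbundle $F$ has $\sum_jj\rk F_j\ge0$. If the inequality is strict, then $\deg_\tau F<0$ for large $\tau$, and $F$ is not a step of the Harder--Narasimhan filtration. Otherwise $\deg_\tau F$ does not depend on $\tau$.

So the canonical reduction and its vector are constant for large $\tau$, uniformly on substacks of finite type. By \eqref{eq:can}, we get $\la_B=\la_A$ and $\sigma=\pr_B\mu(d')$. Conversely, by i), the graded chain of such a reduction lies in $\cZ(A,d)$, and then so does the chain itself.

The strata are described as in Proposition \ref{prop:wall}. A substack of finite type meets only finitely many of them, so their codimensions tend to infinity.
\end{proof}

\section{The extremal stacks}

In this section $G$ is admissible.

\subsection{Regular flats}

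\begin{lemma}\label{lem:table}
If $A$ is regular, one of the following holds.

{\rm a)} $U_A$ is a sum of $r\le2$ lines, on which $K_A$ acts by linearly independent characters $\chi_1,\dots,\chi_r$.

{\rm b)} $U_A$ has dimension $a=4$ or $a=8$, and the derived group of $K_A$ acts as $\SL_2\times\SL_2$ on $\C^2\otimes\C^2$, or as $\Spin_7$ on its spin representation. In particular, $K_A$ preserves a non-degenerate quadratic form $Q$ up to a character $\chi_Q$, and its open orbit is $\{Q\ne0\}$.
\end{lemma}

\begin{proof}
The case $\la_A=0$ is a) with $r=0$. Otherwise let $h=2\la_A$. The non-zero nilpotent $K$-orbits in $\fp$ are listed in \cite[Chapter~9]{CM}. They give the following modules $\fp_{h=2}$ for the centralizer of $h$.
\begin{center}
\begin{tabular}{lcc}
 & minimal orbits & remaining orbit\\ \hline
$\mathfrak{so}(n,1)$ & $\C$ & none\\
$\mathfrak{sl}(3,\R)$ & $\C$ & $\C$\\
$\mathfrak{su}(n,1)$ $(n\ge2)$, $\mathfrak{sl}(3,\C)$ & $\C$ & $\C\oplus\C$\\
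$\mathfrak{sp}(n,1)$ $(n\ge2)$, $\mathfrak{sl}(3,\HH)$ & $\C$ & $\C^2\otimes\C^2$\\
$\mathfrak f_{4(-20)}$, $\mathfrak e_{6(-26)}$ & $\C$ & spin module of $\Spin_7$
\end{tabular}
\end{center}
Indeed, in the last column $h$ is $(2,2,0,\dots,0;0)$ for $\Sp_{2n}\times\Sp_2$ acting on $\C^{2n}\otimes\C^2$, and $(2,2,0)$ for $\Sp_6$ acting on $\bigwedge^2_0\C^6$. It is $(4,0,0,0)$ for $\Spin_9$ acting on $\C^{16}$. For $F_4$ acting on $\C^{26}$ it is twice the coroot of a short root.

The pair $(K_A,U_A)$ is obtained from an entry of the table by taking the centralizer and the fixed space of a torus which fixes $e$. For $\C^2\otimes\C^2$ the stabilizer acts through the diagonal $\SL_2$, and a proper fixed space is a sum of two lines. For the spin module the stabilizer is $G_2$, acting on $\C\oplus\C^7$. A proper fixed space is then either a sum of two lines, or is $\C^2\otimes\C^2$ with centralizer locally isomorphic to $\GL_2\times\SO_3$ in $\Spin_7$.

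The characters in a) are independent because there is an open orbit.
\end{proof}

\subsection{Their Poincar\'e series}
For $\psi\in\Hom(\pi,\C^*)$, set
$$
\zeta_1(x)=\frac{(1+tx)^{2g}}{(1-x)(1-t^2x)},\qquad\zeta_\psi(x)=(1+tx)^{2g-2}\quad(\psi\ne1),
$$
and let $J=(1+t)^{2g}/(1-t^2)$. We write $[x^N]$ for the coefficient of $x^N$. By \cite{AB}, each component of the stack of $K_A$-bundles has Poincar\'e series
$$
b_A=J^{\dim Z(K_A)}\prod_i\zeta_1(t^{2d_i-2}),
$$
where the $d_i$ are the degrees of the basic invariants of the derived group.

\begin{proposition}\label{prop:zeta}
For regular $A$, the stack $\cZ=\cZ(A,d)$ is almost of finite type.

{\rm i)} In case {\rm a)}, with $N_i=\chi_i(\mu(d))+2g-2$,
\begin{equation}\label{eq:za}
P(\cZ)=\frac{b_A}{J^r}\sum_{(\psi_i)}\prod_{i=1}^r[x^{N_i}]\,\zeta_{\psi_i}(x).
\end{equation}
The sum is over the tuples with $\sum_i\chi_i\otimes\psi_i=0$ in the group $X^*(K_A)\otimes\Hom(\pi,\C^*)$.

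{\rm ii)} In case {\rm b)}, with $N=\chi_Q(\mu(d))+4g-4$,
\begin{equation}\label{eq:zb}
P(\cZ)=\frac{b_A}{J\,\zeta_1(t^{a-2})}\sum_{\chi_Q\otimes\psi=0}[x^N]\,\zeta_\psi(x)\,\zeta_\psi(t^{a-2}x).
\end{equation}
\end{proposition}

\begin{proof}
We spread out all the data, with $K_A$ split, and count points over finite fields $\FF_q$ of large characteristic. Points are weighted by the inverse orders of their automorphism groups. The \emph{normalized count} of a stack is its count divided by $q^{\dim}$.

\emph{Step 1: very unstable bundles.} Let $\nu\in\ft$ be the Harder--Narasimhan type of the $K_A$-bundle $E$, and let $\ell(\nu)$ be the sum of $\alpha(\nu)$ over the positive roots of $K_A$. In any characteristic, the bundles of type $\nu$ have codimension $\ell(\nu)+O(1)$. Each of them has a Borel reduction with slope at bounded distance from $\nu$. Therefore
$$
h^0(E(U_A)\otimes\omega)\le\sum_\chi\max(\chi(\nu),0)+O(1).
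$$

We claim that on $\cZ$ the right-hand side is at most $\frac12\ell(\nu)+O(1)$. In case a) it is bounded. For $\Spin_7$, with $\nu=(u,v,w)$ dominant, the claim is the inequality
$$
\max(2u,\,u+v+w)\le\tfrac12(5u+3v+w).
$$
For $\SL_2\times\SL_2$ the weights are $\pm u\pm v$ and the positive roots are $2u$ and $2v$. Since $Q(\phi)\ne0$, two opposite weights are bounded below. So $u-v$ is bounded, and the claim follows.

Thus the locus $\ell(\nu)\ge m$ in $\cZ$ has codimension at least $m/2-O(1)$, and $\cZ$ is almost of finite type. For fixed $m$, the same estimate bounds the contribution of this locus to the normalized count by $O(q^{-m/2+C})$, with $C$ independent of $m$ and $q$.

\emph{Step 2: from counts to series.} Apply generic base change and the trace formula \cite{Be} to the open substacks $\ell(\nu)<m$, and let $m$ grow. By Step 1, it suffices to express the normalized count of $\cZ$, over all extensions of $\FF_q$, as a convergent series in Weil numbers. The series $P(\cZ)$ is then obtained by replacing each Weil number of weight $-w$ by $(-t)^w$.

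This substitution sends the normalized counts of a component of the stack of $K_A$-bundles and of the stack of line bundles to $b_A$ and $J$ \cite{Ha,HN}. It sends $L(\psi,x/q)$ to $\zeta_\psi(x)$, where $L(\psi,x)$ is the $L$-function of an unramified character $\psi$ of finite order.

\emph{Step 3: case {\rm a)}.} A point of $\cZ$ is a bundle $E$ with effective divisors $D_i$ of degrees $N_i$ and isomorphisms $E(\chi_i)\otimes\omega\cong\mathcal O(D_i)$. By invariance of Haar measure, the tuple $(E(\chi_i))_i$ is equidistributed on a coset of the image of $X_*(K_A^{\rm ab})\otimes\Pic^0(\FF_q)$ in $\Pic^0(\FF_q)^r$.

Enlarge $\FF_q$ so that the relevant torsion of the Jacobian is rational. The characters of $\Pic^0(\FF_q)^r$ which are trivial on this image then correspond to the tuples $(\psi_i)$ in the statement. Expand the characteristic function of the coset in these characters. The sums over the $D_i$ give the coefficients of the functions $L(\psi_i,x)$, and we obtain \eqref{eq:za}.

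\emph{Step 4: case {\rm b)}.} Map a chain $(E,\phi)$ to $(E,\xi)$, where $\xi=Q(\phi)$ is a non-zero section of the line bundle $E(\chi_Q)\otimes\omega^2$ of degree $N$. Let $F$ be the function field, $\mathbb A$ its ring of ad\`eles, and $\widetilde K$ the simply connected cover of the derived group of $K_A$.

The group $\widetilde K$ is transitive on each quadric $\{Q=\xi\}$. The stabilizer of a rational point is a split simply connected group: $\SL_2$ or $G_2$, times the factors which act trivially. It has trivial Galois cohomology over $F$ and over its completions, so $\widetilde K$ is also transitive on rational and on ad\`elic points. Both $\widetilde K$ and the stabilizer have Tamagawa number one \cite{Ha}.

Weil's mean value formula \cite[\S2.4]{We} now says that the number of $\phi$ with $Q(\phi)=\xi$, averaged over $\widetilde K(F)\backslash\widetilde K(\mathbb A)$, is the Tamagawa volume of the integral points of the quadric. As $Q$ is split of rank $a$, the classical local densities give the value
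$$
q^{\,\delta}\prod_v\Bigl((1-q_v^{-a/2})\sum_{k=0}^{\operatorname{ord}_v\xi}q_v^{-k(a/2-1)}\Bigr).
$$
Here $v$ runs over the places of $F$, and $\delta$ is the Euler characteristic of $E(U_A)\otimes\omega$ minus that of $E(\chi_Q)\otimes\omega^2$.

Since $\widetilde K(\mathbb A)$ has normal image in $K_A(\mathbb A)$, we may replace the number of $\phi$ by this average in the count. The factor $q^\delta$ disappears on normalization. The product of the first local factors becomes $\zeta_1(t^{a-2})^{-1}$. Finally we sum over the divisor of $\xi$ as in Step 3. The second local factors replace $L(\psi,x)$ by $L(\psi,x)L(\psi,q^{1-a/2}x)$, and we obtain \eqref{eq:zb}.
\end{proof}

\subsection{The recursion}

\begin{theorem}\label{thm:main}
Let $G$ be admissible. For every $g\ge2$ and $c\in\pi_1(G)$, the equivariant Poincar\'e series of $\Hom_c(\pi,G)$ is given by \eqref{eq:morse}, and each term of that sum is determined by \eqref{eq:wall}, \eqref{eq:infty}, \eqref{eq:za} and \eqref{eq:zb}.
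\end{theorem}

\begin{proof}
We compute $P_\tau(A,d)$ by induction on the codimension of $A$, for all $\tau>0$ and, under the hypothesis of Proposition \ref{prop:smooth}, ii), for $\tau=0^-$.

If $A$ is not regular, then $P_\infty(A,d)=0$. Otherwise the left-hand side of \eqref{eq:infty} is given by Proposition \ref{prop:zeta}, and all terms on the right other than $P_\infty(A,d)$ belong to larger flats. This determines $P_\infty(A,d)$, and settles the case $\la_A=0$.

At a wall $\tau$, the difference of the two expansions \eqref{eq:wall} expresses $P_{\tau^-}(A,d)-P_{\tau^+}(A,d)$ in terms of larger flats. There are finitely many walls between $0$ and $\tau_0(A,d)$.
\end{proof}

\section{Examples}

Write $S_N=[x^N]\,\zeta_1(x)$ for the Poincar\'e polynomial of the $N$-th symmetric power of $X$. For $m\ge3$ and $w\in\Z/2$, let $B_m^w$ be the equivariant Poincar\'e series of $\Hom_w(\pi,\SO(m))$. It is given in closed form in \cite{LR}. In particular,
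$$
B_3^w=\frac{(1+t^3)^{2g}-t^{2g+2-2w}(1+t)^{2g}}{(1-t^2)(1-t^4)},\qquad w=0,1 .
$$

\subsection{Real hyperbolic spaces}
Put $B_2^0=J$, $B_1^0=1$, $B_0^0=2$, and $B_m^1=0$ for $m\le2$. Let $\mathcal N_{k,d}$ be the moduli space of stable pairs, consisting of a vector bundle and a section, of rank $k$ and degree $k(2g-2)-d$, for a stability parameter slightly below $2g-2$. It is smooth and projective, and its Poincar\'e polynomial is known in every rank \cite{MR}.

\begin{theorem}\label{thm:so}
For $G=\SO_0(n,1)$, $n\ge3$, and $w\in\Z/2$,
$$
P^G_w(t)=B_n^w+\sum_{k=1}^{\lfloor n/2\rfloor}\ \sum_{d=1}^{2g-2}t^{\,2d(n-k-1)+(g-1)k(2n-3k-1)}\,P(\mathcal N_{k,d})\,B_{n-2k}^{w+d}.
$$
\end{theorem}

\begin{proof}
Here $K=\SO(n,\C)$ and $\fp=\C^n$. The coordinates of a vector $\la_A$ lie in $\{0,\pm1\}$. The non-zero dominant ones are $(1^k,0,\dots,0)$, together with $(1,\dots,1,-1)$ if $n=2k$. The latter accounts for the convention $B_0^0=2$.

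We have $K_A=\GL_k\times\SO_{n-2k}$ and $U_A=\C^k$. An $A$-chain thus consists of an $\SO_{n-2k}$-bundle $W_0$, a vector bundle $W_1$ of rank $k$ and degree $-d$, and a section $\phi$ of $W_1\otimes\omega$. Its topological type is $w_2(W_0)+d$.

By \eqref{eq:ss}, the chain lies in a critical stack exactly when the following conditions hold:
\begin{itemize}
\item $W_0$ is a semistable vector bundle;
\item every non-zero subbundle of $W_1$ has negative degree;
\item every quotient of $W_1$ in which $\phi$ vanishes has non-negative degree.
\end{itemize}
The last two conditions define $\mathcal N_{k,d}$, and they force $1\le d\le2g-2$.

No weight has $\chi(\la)>1$. The roots with $\alpha(\la)>0$ make up $(W_1\otimes W_0)\oplus\bigwedge^2W_1$, which has rank $k(2n-3k-1)/2$ and degree $-d(n-k-1)$. Now apply Theorem \ref{thm:perfect}.
\end{proof}

\begin{example}
We have $P(\mathcal N_{1,d})=S_{2g-2-d}$. For $k=2$, the walls are the integers $0\le\tau\le2g-2-d$, and \eqref{eq:wall} gives
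$$
P(\mathcal N_{2,d})=J\sum_{i=0}^{2g-2-d}\bigl(t^{2i}-t^{2(5g-5-d-2i)}\bigr)S_i ,
$$
in agreement with Thaddeus \cite{Th}. This makes the cases $n\le5$ fully explicit. For $n=3$ the group is $\mathrm{PSL}(2,\C)$, and we recover the parts of the series in \cite{H1,DWWW} which are invariant under $H^1(X,\Z/2)$.
\end{example}

\subsection{The group $\SL(3,\R)$}

\begin{theorem}\label{thm:sl3}
Let $G=\SL(3,\R)$ and $w\in\Z/2$.

{\rm i)} The equivariant Poincar\'e series of $\Hom_w(\pi,G)$ is
\begin{multline*}
B_3^w+\sum_{\substack{0\le k\le2g-3\\ k\equiv w}}t^{2k}S_k\\
+\sum_{\substack{1\le d\le g-1\\ d\equiv w}}t^{2(d+g-1)}\Bigl(S_{2g-2-2d}+(2^{2g}-1)\binom{2g-2}{2d}t^{2g-2-2d}\Bigr).
\end{multline*}

{\rm ii)} The ordinary Poincar\'e polynomial of $\Hom_w(\pi,G)\git G$ is obtained by replacing $B_3^w$ with the Poincar\'e polynomial of $\Hom_w(\pi,\SO(3))/\SO(3)$. For $w=1$ this changes nothing.
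\end{theorem}

\begin{proof}
i) We have $K=\SO(3,\C)$ and $X_*(T)=\Z$. The roots are $\pm1$, and the weights of $\fp$ are $0,\pm1,\pm2$. So $\la\in\{0,\frac12,1\}$. For $\la\ne0$ we have $K_A=T$, and the critical stacks consist of the chains with $\phi\ne0$ and slope $-d<0$, where $d\equiv w$. The index is $2g-2-d$ for $\la=1$ and $d+g-1$ for $\la=\frac12$. Apply \eqref{eq:za} with $\chi_1=1$ and with $\chi_1=2$, respectively.

ii) The stratum $\la=0$ is a union of fibres of $p$. Its image in $M$ retracts onto the projective moduli space of semistable $K$-bundles, so its $k$-th cohomology has weights $\le k$.

No non-trivial torus of $K$ fixes a non-zero nilpotent vector of $\fp$. Hence stabilizers are finite over the remaining fixed points of $M$. This condition is open and $\C^*$-invariant, so it holds over a neighbourhood of the remaining strata. Their cohomology with supports is therefore the same in $M$ and in $\cM_c$, and it is pure by \eqref{eq:thom}. The connecting homomorphisms again vanish for reasons of weight.

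For $w=1$, semistable $K$-bundles have finite automorphism groups.
\end{proof}

The term $k=0$ is the Hitchin component. For $g=2$ and $w=1$ we obtain
$$
(1+t^2+4t^3+t^4+t^6)+t^2(1+4t+t^2)+16t^4=1+2t^2+8t^3+18t^4+t^6 .
$$

\subsection{Concluding remarks}\label{sub:end}
i) Admissibility enters in two places. The first is Lemma \ref{lem:commute}. Every other non-compact simple group contains two commuting copies of $\mathfrak{sl}(2,\R)$ in its Lie algebra, and then we cannot exclude obstructions of non-positive weight. The second is Lemma \ref{lem:table}. Propositions \ref{prop:wall} and \ref{prop:large} hold for every $G$ when $\tau>0$, but in general the stabilizer of the open orbit has non-central components, and the count in Proposition \ref{prop:zeta} does not apply. We make no claim about $P^G_c$ for these groups, the simplest of which is $\Sp(4,\R)$.

ii) Apart from Theorem \ref{thm:sl3}, ii), our results concern equivariant cohomology. They do not determine the ordinary or the intersection cohomology of the singular quotient $\Hom(\pi,G)\git G$.

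\end{document}
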